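# Agnostic Learning with Optimal Label Complexity

Claude

*Autonomous unpublished manuscript*

## Abstract

We give agnostic learners that use an optimal number of labels. Let the concept class have VC dimension $d$ and best error $\beta$. For failure probability $\delta$, write $d_\delta=d+\ln(1/\delta)$.

- For passive learning, we show that bagging, with a voting threshold chosen on held-out data, has the optimal error $\beta+O(\sqrt{\beta d_\delta/n}+d_\delta/n)$. This answers two questions of Hanneke, Larsen, and Zhivotovskiy (FOCS 2024): whether voting can attain this rate, and whether it can be attained efficiently from an oracle for empirical risk minimization (ERM).
- For active learning, we give an oracle-efficient learner whose query complexity has the optimal leading term $O(d_\delta\beta^2/\varepsilon^2)$. Hanneke (NeurIPS 2025) attained this term without an efficiency guarantee.
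- Setting efficiency aside, we show that the worst-case query complexity of agnostic active learning is $\Theta(d_\delta(\beta^2/\varepsilon^2+1/\varepsilon))$, with no logarithmic factors.

The learners build on an idea from Blanc's work on robust learning: form a mixture of concepts, then act on a function of its pointwise mean.

## 1 Introduction

An agnostic learner must nearly match the best error $\beta$ in a concept class, with no assumption on the data. When $\beta$ is small, it should need fewer labels. ERM does not take full advantage of this. In passive learning, every proper learner loses a logarithmic factor on some class [HLZ24]. In active learning, the known reductions to ERM lose a factor that can erase the benefit of choosing queries. Recent work avoids these losses with improper learners that search the class in ways an ERM oracle is not known to support. This leaves a basic question.

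> *Is the ability to run ERM enough to learn from the optimal number of labels?*

**Mixtures vs. functions of their means.** Sampling a concept from a mixture only averages the errors of its members. Blanc [Bla26] showed, for adversarial noise, that one can do strictly better by passing the mixture's pointwise mean through a *link function* and predicting at random with the resulting bias. The link is chosen to make a linear inequality hold, and the mixture is built from ERM calls.

We bring this idea to label complexity. If a fraction $v$ of the mixture votes $+1$, predict $+1$ with probability

$$g_\alpha(v)=\min\Big\{1,\ \frac{(v-\alpha)_+}{1-2\alpha}\Big\}.$$

If a fraction $q$ of the mixture errs on an example, this hypothesis errs with probability at most $(q-\alpha)_+/(1-2\alpha)$. It forgives rare mistakes and pays a factor $1+O(\alpha)$ on the others. Rare mistakes turn out to be the entire source of ERM's suboptimality.

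## 2 Our results

### 2.1 Passive learning

When $\beta$ is bounded away from $1/2$, the worst-case excess error from $n$ examples is $\Omega(\sqrt{\beta d_\delta/n}+d_\delta/n)$ [DGL96, Chapter 14]. Three works approach this bound.

1. Hanneke, Larsen, and Zhivotovskiy [HLZ24] match it when $\beta\ge (d/n)\,\mathrm{polylog}(n/d)$. They ask for a learner that is efficient given ERM. They also ask whether voting methods such as bagging [Bre96], which is optimal when $\beta=0$ [Lar23], extend to the agnostic case.
2. Asilis, Høgsgaard, and Velegkas [AHV25] give an ERM-based learner with these additive terms, but with $2.1\beta$ in place of $\beta$.
3. Mathiasen, Qian, and Zhivotovskiy [MQZ26] match the bound for every $\beta$ using orientations of one-inclusion graphs. We know of no efficient ERM implementation of their learner.

We answer both questions of [HLZ24].

**Theorem 1** (Optimal passive learning from ERM, see Theorem 5.1). *There is a learner that makes $O(n\log n)$ ERM calls and, with probability $1-\delta$, outputs a classifier of error at most*

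$$\beta+O\Big(\sqrt{\frac{\beta d_\delta}{n}}+\frac{d_\delta}{n}\Big).$$

*It does not need to know $\beta$, $d$, or $\delta$.*

### 2.2 Active learning with an ERM oracle

An active learner sees unlabeled examples and pays for each label it queries. Excess error $\varepsilon$ requires $\Omega(d_\delta\beta^2/\varepsilon^2)$ queries [Kää06, BDL09]. The bounds for earlier oracle-based learners [DHM07, BHLZ10, HAHLS15] have the disagreement coefficient in their leading term. That coefficient can be as large as $1/(\beta+\varepsilon)$, in which case they are no better than passive learning.

Hanneke [Han25] removed this factor. His bound is $O(d_\delta\beta^2/\varepsilon^2)+\tilde O(d_\delta\min\{\mathfrak s,1/\varepsilon\})$, where $\mathfrak s$ is the star number. His learner searches over pairs of surviving concepts and over decision lists. To our knowledge, the following is the first oracle-efficient learner with this guarantee.

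**Theorem 2** (Efficient active learning, see Theorem 7.1). *There is an active learner that, with probability $1-\delta$, reaches error $\beta+\varepsilon$ using*

$$O\Big(\frac{d_\delta\beta^2}{\varepsilon^2}\Big)+\tilde O\big(d_\delta\min\{\mathfrak s,1/\varepsilon\}\big)$$

*queries. It runs in time $\mathrm{poly}(d_\delta,1/\varepsilon)$ given a weighted ERM oracle, and does not need to know $\beta$.*

### 2.3 The exact query complexity

When $\beta\le\sqrt\varepsilon$, the second term above dominates in the worst case, so its logarithmic factors matter. We remove them.

**Theorem 3** (Optimal active learning). *There is an active learner that, with probability $1-\delta$, reaches error $\beta+\varepsilon$ using*

$$O\Big(d_\delta\Big(\frac{\beta^2}{\varepsilon^2}+\frac1\varepsilon\Big)\Big)$$

*queries. It does not need to know $\beta$.*

For $d\ge2$, small $\varepsilon$ and $\delta$, and $2\varepsilon\le\beta\le1/4$, this is optimal up to a constant factor over classes of VC dimension $d$. The first term is necessary by [Kää06, BDL09], and the second by Claim 9.1. The learner of Theorem 3 is not oracle-efficient, and we leave open whether it can be made so.

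### 2.4 Broader observations and connections

**What comes from Blanc.** We take the design principle of [Bla26], not its theorems. Besides the link function, we borrow the device of giving every candidate concept its own error budget, stated as a linear inequality that an ERM oracle can test.

**What comes from elsewhere.** We pass from a leave-one-out bound to high probability by averaging over prefixes, following [ACSZ23]. The same conversion, followed by a validated threshold, is used in [MQZ26]. Montasser [Mon26] gives a leave-one-out analysis of bagging for realizable robust learning. Isolating a small region of high variance, or else beating every concept, is the strategy of [HLZ24, Han25]. The query probabilities in Section 7 adapt [BHLZ10], and the star-number argument follows [HY15]. The update in Section 8 is a promotion step in the style of Winnow [Lit88].

## 3 Technical overview

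### 3.1 Passive learning

**Step 1: Reduce to an inequality about the mixture.** Our mixture is the output of ERM on a random half of the data. Let $q_i$ be the probability that it errs on example $i$ when that example is held out. The link makes $\sum_i(q_i-\alpha)_+$ the quantity to bound.

**Step 2: Ignore the forgiven examples.** Only the set $W=\{i:q_i>\alpha\}$ contributes, and $W$ does not depend on which half is drawn. So ERM overfits on $W$ by only $O(\sqrt{d|W|})$ mistakes. The link subtracts $\alpha|W|$. The difference is $O(d/\alpha)$, whatever the size of $W$, and no logarithm appears.

**Step 3: Remove the randomness.** Applying $g_\alpha$ is the same as thresholding the vote at a uniform point of $[\alpha,1-\alpha]$. Some fixed threshold does at least as well, and held-out data finds a nearly best one.

### 3.2 Active learning

We maintain a *certificate*, which bounds each concept's excess error up to a slack $\gamma$, and we halve $\gamma$ in each round. Let $b$ be the concept with the best bound. We greedily build a mixture of good concepts that disagree with $b$ in new places.

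If some new piece of disagreement contains few errors of $b$, discarding it gives a classifier at least as good as every concept. Otherwise, the union $R$ of the pieces has mass $O(\beta+\gamma)$. We can then afford to sample $R$ densely. Outside $R$, each good concept differs from $b$ on mass $O(\gamma)$, so sparse sampling suffices there.

Sparse sampling still pays $d\log(1/\gamma)$ for a union bound. For Theorem 3, we first screen the space by thresholding the mean of a second mixture. Each error of $b$ missed by the screen multiplies some weights by $\gamma^{-\Omega(1)}$. This cancels the logarithm.

## 4 Preliminaries and notation

**Learning models.** Examples $z=(x,y)\in X\times\{\pm1\}$ are drawn i.i.d. from $\mathcal D$, and $\mathrm{err}(h)=\Pr[h(x)\ne y]$. The class $\mathcal C$ has VC dimension $d\ge1$, and $\beta=\mathrm{err}(c^\star)$ is its least error. If the infimum is not attained, use a nearly optimal $c^\star$. We make the usual measurability assumptions and take $\varepsilon,\delta\le1/2$. We prove our bounds with failure probability $O(\delta)$ and excess error $O(\varepsilon)$, which suffices after rescaling.

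An active learner receives the $x$ parts of $N$ examples and adaptively queries their labels. Its error and query bounds must hold together with probability $1-\delta$.

An ERM oracle returns any concept with the fewest mistakes on a given sample. A weighted ERM oracle minimizes any *linear* function $c\mapsto\sum_iw_ic(x_i)$.

The star number $\mathfrak s$ is the largest $s$ for which there are $c_0,\dots,c_s\in\mathcal C$ and $x_1,\dots,x_s$ such that, for $i,j\ge1$, $c_j(x_i)\ne c_0(x_i)$ exactly when $i=j$.

**Fact 4.1** (VC classes [Hau95, Ver18]). *There is an absolute constant $C_0$ such that every set family $\mathcal A$ of VC dimension at most $d$ satisfies the following.*

- *(a) For any points $u_1,\dots,u_m$ and independent uniform signs $\sigma_i$, we have $\mathbb E\sup_{A}\sum_i\sigma_i\mathbf 1[u_i\in A]\le C_0\sqrt{dm}$.*
- *(b) With probability $1-\delta$ over $m$ i.i.d. points, every $A\in\mathcal A$ has empirical mass within $C_0\sqrt{d_\delta/m}$ of its true mass.*
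- *(c) For any distribution and $r\in(0,1]$, some subfamily of size at most $(2/r)^{C_0d}$ approximates every $A\in\mathcal A$ up to a symmetric difference of mass $r$.*
- *(d) On $m$ points, $\mathcal A$ induces at most $(m+1)^d$ subsets.*

The error sets of $\mathcal C$ have VC dimension at most $d$. By (d), applying a fixed Boolean function to $K$ concepts gives a class of VC dimension $O(dK\log 2K)$.

**Fact 4.2** (Multiplicative concentration). *Let $Y_t\in[0,1]$ be adapted to a filtration, with conditional means $\mu_t$, and let $\alpha\in(0,1]$. Each of the following holds with probability $1-\delta$, simultaneously for all initial segments:*

$$\sum Y_t\le(1+\alpha)\sum\mu_t+\frac{\ln(1/\delta)}\alpha,\qquad \sum\mu_t\le(1+\alpha)\sum Y_t+\frac{2\ln(1/\delta)}\alpha.$$

This is Ville's inequality combined with the conditional bounds $\mathbb E e^{\alpha Y_t}\le e^{\alpha(1+\alpha)\mu_t}$ and $\mathbb E e^{-\alpha Y_t}\le e^{-\alpha\mu_t/(1+\alpha)}$.

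## 5 Passive learning: Proof of Theorem 1

> **Bag**$(z_1,\dots,z_n;M)$. Let $m=\lfloor n/3\rfloor$.
>
> 1. Independently for $j=1,\dots,M$, draw $t$ uniformly from $\{m,\dots,2m-1\}$ and keep each of $z_1,\dots,z_t$ with probability $1/2$. Let $c_j$ be the output of ERM on the kept examples, given in random order.
> 2. Let $v(x)$ be the fraction of the $c_j$ with $c_j(x)=+1$. For $\theta\in[0,1]$, let $h_\theta(x)=+1$ if $v(x)>\theta$, and $-1$ otherwise.
> 3. Output an $h_\theta$ with the fewest mistakes on $z_{2m+1},\dots,z_{3m}$.

**Theorem 5.1** (Formal version of Theorem 1). *There is an absolute constant $C$ such that, if $n\ge3$ and $M\ge C(1+\beta n/d_\delta)\ln(n/\delta)$, then with probability $1-\delta$ the output of* Bag *has error $\beta+O(\sqrt{\beta d_\delta/n}+d_\delta/n)$.*

The conclusion is vacuous when $d_\delta>n$. Otherwise, $M=O(n\log n)$ meets the condition for all $\beta$, $d$, and $\delta$.

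For a multiset $S$, let $q(z;S)$ be the probability that ERM errs on $z$ when each element of $S$ is kept with probability $1/2$. The random ordering makes this well defined. The main ingredient is the following bound.

**Claim 5.2** (The link absorbs overfitting). *Suppose some concept makes $K$ mistakes on $z_1,\dots,z_s$. Let $q_i=q(z_i;\{z_j\}_{j\ne i})$. For every $\alpha>0$,*

$$\sum_{i}(q_i-\alpha)_+\le K+\frac{C_0^2d}\alpha.$$

The next claim transfers this bound to $\mathcal D$. Let $\bar q(z)=\frac1m\sum_{t=m}^{2m-1}q(z;\{z_1,\dots,z_t\})$, which is the probability that $c_1$ errs on $z$ given the data.

**Claim 5.3** (Averaging over prefixes). *For fixed $\alpha\in(0,1]$, with probability $1-3\delta$,*

$$\mathbb E_{z\sim\mathcal D}\,(\bar q(z)-\alpha)_+\le(1+\alpha)^3\beta+O\Big(\frac{d_\delta}{\alpha m}\Big).$$

**Claim 5.4** (Choosing the threshold). *Let $f_0\ge f_1\ge\dots\ge f_M$ be pointwise ordered classifiers with least error $e$, and let $\lambda=\ln(1/\delta)$. With probability $1-O(\delta)$, an empirical minimizer on $m$ fresh examples has error $e+O(\sqrt{e\lambda/m}+\lambda/m)$.*

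**Plan for this section.** We derive the theorem first, then prove the claims in Sections 5.1–5.3.

*Proof of Theorem 5.1.* Set $\alpha=\min\{1/8,\sqrt{d_\delta/(\beta n)}\}$. This parameter appears only in the analysis.

Let $\hat q(z)$ be the fraction of $c_1,\dots,c_M$ that err on $z$. For each $z$, Hoeffding's inequality gives

$$\Pr[\hat q(z)>\bar q(z)+\alpha]\le e^{-2M\alpha^2}\le\delta/n.$$

By Markov's inequality, with probability $1-\delta$ such $z$ have total mass at most $1/n$. In that case,

$$\mathbb E_z(\hat q(z)-2\alpha)_+\le\mathbb E_z(\bar q(z)-\alpha)_++1/n.$$

Draw $\theta$ uniformly from $[2\alpha,1-2\alpha]$. For either label, $h_\theta$ errs on $z$ with probability $g_{2\alpha}(\hat q(z))\le(\hat q(z)-2\alpha)_+/(1-4\alpha)$. Hence, by Claim 5.3,

$$\min_\theta\mathrm{err}(h_\theta)\le\frac{(1+\alpha)^3\beta+O(d_\delta/(\alpha n))}{1-4\alpha}=\beta+O\Big(\sqrt{\frac{\beta d_\delta}n}+\frac{d_\delta}n\Big).$$

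There are at most $M+1$ distinct $h_\theta$. They are pointwise ordered and independent of the validation examples. Their least error is $O(\beta+d_\delta/n)$, so Claim 5.4 completes the proof. ∎

### 5.1 Proof of Claim 5.2

Let $I$ contain each index independently with probability $1/2$. Let $e_i$ indicate that ERM, run on the examples in $I$, errs on $z_i$. Set $\sigma_i=-1$ for $i\in I$ and $\sigma_i=+1$ otherwise.

Conditioned on $i\notin I$, the set $I$ is a random half of the other indices. So $\mathbb E[e_i\mathbf 1[i\notin I]]=q_i/2$. ERM does at least as well on $I$ as the given concept, so $\mathbb E\sum_{i\in I}e_i\le K/2$.

The set $W=\{i:q_i>\alpha\}$ does not depend on $I$. Therefore Fact 4.1(a) gives

$$\frac12\sum_{i\in W}q_i=\mathbb E\sum_{i\in W\cap I}e_i+\mathbb E\sum_{i\in W}\sigma_ie_i\le\frac K2+C_0\sqrt{d|W|}.$$

It follows that

$$\sum_i(q_i-\alpha)_+\le K+2C_0\sqrt{d|W|}-\alpha|W|\le K+C_0^2d/\alpha.\qquad∎$$

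### 5.2 Proof of Claim 5.3

Let $\lambda=\ln(1/\delta)$, and let $K_s$ count the mistakes of $c^\star$ on $z_1,\dots,z_s$. For $m<s\le2m$, define

$$Y_s=\big(q(z_s;\{z_1,\dots,z_{s-1}\})-\alpha\big)_+.$$

We apply Fact 4.2 three times. First, $K_s\le(1+\alpha)\beta s+\lambda/\alpha$ for all $s$.

Second, we run time backward. Let $\mathcal G_s$ be generated by the multiset $\{z_1,\dots,z_s\}$ and the sequence $z_{s+1},\dots,z_{2m}$. Then $\mathcal G_s\subseteq\mathcal G_{s-1}$, and $Y_s$ is $\mathcal G_{s-1}$-measurable. Given $\mathcal G_s$, the example $z_s$ is a uniform element of the multiset. So Claim 5.2 gives $\mathbb E[Y_s\mid\mathcal G_s]\le(K_s+C_0^2d/\alpha)/s$. Since $s>m$,

$$\sum_sY_s\le(1+\alpha)^2\beta m+O(d_\delta/\alpha).$$

Third, we run time forward:

$$\sum_s\mathbb E[Y_s\mid z_1,\dots,z_{s-1}]\le(1+\alpha)\sum_sY_s+2\lambda/\alpha.$$

The function $q\mapsto(q-\alpha)_+$ is convex, so the left side is at least $m\,\mathbb E_z(\bar q(z)-\alpha)_+$. ∎

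### 5.3 Proof of Claim 5.4

The error set of $f_j$ consists of its false positives $A_j$, which shrink as $j$ grows, and its false negatives $B_j$, which grow. Let $r=4e+4\lambda/m$. Call $j$ *admissible* if both $A_j$ and $B_j$ have mass at most $r$. The best index is admissible, and by Fact 4.2 its empirical error is at most $2e+\lambda/m$.

Every $A_j$ of mass above $r$ contains the smallest such set. By Fact 4.2, that one set has empirical mass above $r/2-\lambda/m=2e+\lambda/m$. The same holds for the $B_j$. So every empirical minimizer is admissible.

The admissible error sets have VC dimension at most $1$. They all lie in $G=A_{j_1}\cup B_{j_2}$, where $j_1$ and $j_2$ are the first and last admissible indices. This set has mass at most $2r$.

Let $m_G$ be the number of examples in $G$. Bernstein's inequality gives $|m_G-m\mathcal D(G)|=O(\sqrt{mr\lambda}+\lambda)$. Apply Fact 4.1(b) conditionally on $m_G$. Each admissible error set $H$ then contains $m_G\mathcal D(H\mid G)\pm O(\sqrt{m_G\lambda})$ examples. So every admissible empirical error is within $O(\sqrt{r\lambda/m}+\lambda/m)$ of the true error, which proves the claim. ∎

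## 6 A common procedure for active learning

This section gives the part shared by Theorems 2 and 3. Assume that $\varepsilon$ is a power of $1/2$.

**The pool.** All our outputs will have the form "follow $c$ wherever one of $c_1,\dots,c_J$ disagrees with $b$, and follow $b$ elsewhere," with $J\le1/\varepsilon$ and all these concepts in $\mathcal C$. This class contains $\mathcal C$ and has VC dimension $O((d/\varepsilon)\log(2/\varepsilon))$. Draw a pool of $N=\tilde O(d_\delta/\varepsilon^3)$ examples. By Fact 4.1(b), we may assume that every such classifier has pool error $L(h)$ within $\varepsilon$ of $\mathrm{err}(h)$.

From now on, the pool and its hidden labels are fixed. We identify concepts that agree on the pool, and write $P(A)=|A|/N$ for $A\subseteq[N]$. Let $c^\circ$ minimize $L$ over $\mathcal C$, and let $L^\circ=L(c^\circ)\le\beta+\varepsilon$. It suffices to output a classifier with pool error at most $L^\circ+\varepsilon$.

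**Definition 6.1** (Certificate). A function $U:\mathcal C\to\mathbb R\cup\{\infty\}$ is a *$\gamma$-certificate* if $U(c^\circ)<\infty$ and

$$L(c)-L^\circ\le U(c)-U(c^\circ)+\gamma\qquad\text{for all }c\in\mathcal C.$$

Given such a $U$, let $b$ be a minimizer and define

$$\mathrm{gap}(c)=U(c)-U(b),\qquad S_c=\{i:c(x_i)\ne b(x_i)\},\qquad E=\{i:b(x_i)\ne y_i\}.$$

The definition immediately gives

$$L(c)\le L^\circ+\mathrm{gap}(c)+\gamma\qquad\text{and}\qquad\mathrm{gap}(c^\circ)\le\gamma.\tag{1}$$

The second inequality follows by taking $c=b$ and using $L(b)\ge L^\circ$. For $A\subseteq[N]$, let

$$\Delta_A(c)=P(S_c\cap A)-2P(S_c\cap A\cap E).$$

This is the contribution of $A$ to $L(c)-L(b)$.

**The rounds.** The zero function is a $1$-certificate. We run rounds $\gamma=1,\frac12,\dots,2\varepsilon$. Each round either halts with a good classifier or produces a $\gamma/2$-certificate. If no round halts, we output the minimizer of the final certificate, which suffices by (1). In round $\gamma$, set

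$$\delta_\gamma=\delta\varepsilon/\gamma,\qquad D=d+\ln(1/\delta_\gamma),\qquad k=1+L^\circ/\gamma.$$

Then $P(E)\le k\gamma$ by (1). The quantity $k$ is used only in the analysis. Summing over rounds, $\sum\delta_\gamma\le\delta$ and

$$\sum_\gamma k^2D=O\Big(\frac{d_\delta\beta^2}{\varepsilon^2}+\log\frac2\varepsilon\Big(d_\delta+\log\frac2\varepsilon\Big)\Big),\qquad\sum_\gamma\frac D\gamma=O\Big(\frac{d_\delta}\varepsilon\Big).\tag{2}$$

Every round starts as follows.

> **Localize**$(U,\gamma)$. Set $R=\emptyset$. For $j=1,2,\dots$:
>
> 1. Find $c_j$ minimizing $\mathrm{gap}(c)-\frac12P(S_c\setminus R)$. If the minimum is at least $-\gamma$, return $R$.
> 2. Let $T=S_{c_j}\setminus R$. Query $\lceil128\ln(2j^2/\delta_\gamma)\rceil$ uniform points of $T$.
> 3. If less than a $3/16$ fraction lie in $E$, halt. Output the classifier $h_j$ that follows $c_j$ where an earlier $c_i$ disagrees with $b$, and follows $b$ elsewhere.
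> 4. Otherwise, add $T$ to $R$.

The link of Section 1 reappears here. If a fraction $v$ of $c_1,\dots,c_J$ disagree with $b$ at a point, then a fraction $(v-1/J)_+$ of the candidates $h_1,\dots,h_J$ do.

**Lemma 6.2** (Localization). *With probability $1-O(\delta_\gamma)$, using $O(k^2D)$ queries, we obtain one of the following:*

1. *A classifier with pool error at most $L^\circ$.*
2. *A set $R$ and a linear function $\hat\Delta_R$ such that, for all $c\in\mathcal C$,*

$$P(S_c\setminus R)\le2(\mathrm{gap}(c)+\gamma)\qquad\text{and}\qquad|\hat\Delta_R(c)-\Delta_R(c)|\le\gamma/16.\tag{3}$$

*If $U$ is linear, this takes $O(1/\gamma)$ weighted ERM calls.*

Here and below, linear functions may include an additive constant.

*Proof.* Every $T$ reaching Step 2 satisfies

$$P(T)>2(\mathrm{gap}(c_j)+\gamma).\tag{4}$$

The added sets are disjoint, so fewer than $1/(2\gamma)$ are added. This bounds the oracle calls and shows that $h_j$ has the promised form.

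By Hoeffding's inequality and a union bound over $j$, with probability $1-\delta_\gamma$ every test is correct in the following sense. Halting implies $P(T\cap E)<P(T)/4$, and continuing implies $P(T\cap E)>P(T)/8$. Hence $P(R)\le8P(E)\le8k\gamma$ throughout. By (4), at most $4k$ sets are added. So the tests use $O(k\ln(k/\delta_\gamma))=O(k^2D)$ queries.

Suppose we halt. On the pool, $h_j$ differs from $c_j$ exactly on $T$, where it follows $b$. By (1) and (4),

$$L(h_j)=L(c_j)-P(T)+2P(T\cap E)\le L^\circ+\mathrm{gap}(c_j)+\gamma-\tfrac12P(T)\le L^\circ.$$

Suppose instead that $R$ is returned. The first part of (3) is the stopping condition. For the second, $\Delta_R(c)$ is $P(R)$ times the difference between the error rates of $c$ and $b$ on $R$. Estimate both rates from $\lceil(32C_0P(R)/\gamma)^2D\rceil=O(k^2D)$ uniform points of $R$, and apply Fact 4.1(b). ∎

It remains to estimate $\Delta_{R^c}$, the contribution from outside $R$. The next two sections do this in different ways.

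## 7 Efficient active learning: Proof of Theorem 2

**Theorem 7.1** (Formal version of Theorem 2). *With $N=\tilde O(d_\delta/\varepsilon^3)$ unlabeled examples, error $\beta+\varepsilon$ can be reached with probability $1-\delta$ using*

$$O\Big(\frac{d_\delta\beta^2}{\varepsilon^2}+\min\Big\{\frac1\varepsilon,\ \mathfrak s\log^2\frac2\varepsilon\Big\}\Big(d\log N+\log\frac1\delta\Big)\Big)$$

*queries, $O(N\log(2/\varepsilon))$ weighted ERM calls, and polynomial additional time.*

We keep every certificate linear. Fix a round in which Lemma 6.2 returns $R$. For $i\notin R$, let

$$u_i=\gamma+\min\{\mathrm{gap}(c):i\in S_c\},$$

with $u_i=\infty$ if no such $c$ exists. One oracle call computes $u_i$: add to $U$ a sufficiently large penalty for agreeing with $b$ on $x_i$.

Let $A=C(d\ln N+\ln(1/\delta_\gamma))$ for a large constant $C$. Query each $i\notin R$ independently with probability $p_i=\min\{1,A/(Nu_i)\}$, and define the linear function

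$$\hat\Delta_{R^c}(c)=\frac1N\sum_{\substack{i\in S_c\setminus R\\ i\text{ queried}}}\frac{1-2\cdot\mathbf 1[i\in E]}{p_i}.$$

**Claim 7.2** (Accuracy). *With probability $1-\delta_\gamma$, every $c$ satisfies $|\hat\Delta_{R^c}(c)-\Delta_{R^c}(c)|\le(\mathrm{gap}(c)+\gamma)/16$.*

**Claim 7.3** (Cost). *With probability $1-\delta_\gamma$, this makes $O(A\min\{1/\gamma,\ \mathfrak s\log(2/\gamma)\})$ queries.*

*Proof of Theorem 7.1.* Define the linear function $U'=\hat\Delta_R+\hat\Delta_{R^c}+\mathrm{gap}/16$. By (1), (3), and Claim 7.2,

$$U'(c)\ge L(c)-L(b)-\gamma/8\quad\text{for all }c,\qquad U'(c^\circ)\le L^\circ-L(b)+\gamma/4.$$

Subtracting shows that $U'$ is a $\gamma/2$-certificate. The query bound follows from Lemma 6.2, equation (2), and Claim 7.3. Each round makes $O(N)$ oracle calls. ∎

### 7.1 Proof of Claim 7.2

Fix $c$, and let $G=\mathrm{gap}(c)+\gamma$. Every $i\in S_c\setminus R$ has $u_i\le G$, so the estimate is unbiased. Terms with $p_i=1$ are exact. Each other term deviates from its mean by at most $1/(Np_i)\le G/A$. By (3), the total variance is at most $(G/A)P(S_c\setminus R)\le2G^2/A$.

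Bernstein's inequality bounds the probability of a deviation above $G/16$ by $2e^{-\Omega(A)}$. A union bound over the at most $(N+1)^d$ concepts finishes the proof. ∎

### 7.2 Proof of Claim 7.3

The expected number of queries is at most $(A/N)\sum_{i\notin R}1/u_i$. This is at most $A/\gamma$.

For the other bound, consider $W_t=\{i\notin R:u_i\le t\}$. It is the union of the sets $S_c\setminus R$ with $\mathrm{gap}(c)+\gamma\le t$. By (3), each of these has mass at most $2t$.

Take a minimal subfamily with the same union. Each member contains a point lying in no other member. These points and their concepts form a star centered at $b$, so there are at most $\mathfrak s$ of them. Thus $P(W_t)\le2\mathfrak st$.

Each dyadic range of $u_i$ between $\gamma$ and $1$ therefore contributes at most $4\mathfrak s$ to $\frac1N\sum_i1/u_i$. Indices with $u_i>1$ contribute at most $1$. This bounds the expected number of queries, and Fact 4.2 bounds the actual number. ∎

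## 8 Removing the logarithms: Proof of Theorem 3

Fix a round in which Lemma 6.2 returns $R$. Let $V=\{c:\mathrm{gap}(c)\le\gamma\}$, which contains $c^\circ$. By (3), the sets $S_c\setminus R$ with $c\in V$ have mass at most $4\gamma$.

By Fact 4.1(c), these sets have a subfamily $\mathcal F$ with $\ln|\mathcal F|=O(d\ln(2/\gamma))$ that approximates each of them within $\gamma/64$. Let $F_c\in\mathcal F$ be the approximation to $S_c\setminus R$.

We know $P(S_c\setminus R)$ without any queries. So we only need to estimate how many errors of $b$ these sets contain. We first find a small region holding most of the errors relevant to $c^\circ$.

**Lemma 8.1** (Screening). *Let $\Lambda=(2/\gamma)^{1/4}$. With $O(D/\gamma)$ queries, we can find $Q\subseteq[N]$ such that, with probability $1-O(\delta_\gamma)$,*

$$P\big((F_{c^\circ}\cap E)\setminus Q\big)\le\gamma/64\qquad\text{and}\qquad P(Q)=O(\Lambda k\gamma).$$

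We prove the lemma in Section 8.1, after deriving the theorem from it.

*Proof of Theorem 3.* Draw $n'=O(D\ln(2/\gamma)/\gamma)$ fresh uniform pool points, and query only those in $Q$. For $F\in\mathcal F$, let $\phi(F)$ be the fraction of the draws that land in $F\cap E\cap Q$. Each such set has mass at most $4\gamma$. By Bernstein's inequality and a union bound, with probability $1-\delta_\gamma$ every $\phi(F)$ is within $\gamma/64$ of its mean. Together with Lemma 8.1, this gives

$$\phi(F_c)\le P((S_c\setminus R)\cap E)+\frac{2\gamma}{64}\quad\text{for all }c\in V,\qquad\phi(F_{c^\circ})\ge P((S_{c^\circ}\setminus R)\cap E)-\frac{3\gamma}{64}.$$

For $c\in V$, set

$$U'(c)=\hat\Delta_R(c)+P(S_c\setminus R)-2\phi(F_c),$$

and set $U'(c)=\infty$ otherwise. By (3),

$$U'(c)\ge L(c)-L(b)-\frac{8\gamma}{64}\quad\text{for all }c,\qquad U'(c^\circ)\le L^\circ-L(b)+\frac{10\gamma}{64}.$$

So $U'$ is a $\gamma/2$-certificate.

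By Fact 4.2, the number of queries made inside $Q$ is

$$O(n'P(Q)+D)=O\big(Dk\Lambda\ln(2/\gamma)\big)=O\big(Dk^2+D\Lambda^2\ln^2(2/\gamma)\big)=O(Dk^2+D/\gamma).$$

The whole round therefore uses $O(Dk^2+D/\gamma)$ queries. By (2), the total is $O(d_\delta(\beta^2/\varepsilon^2+1/\varepsilon))$. ∎

### 8.1 Proof of Lemma 8.1

Query $n=\lceil CD/\gamma\rceil$ uniform pool points, where $C$ is a large constant. Let $e_1,\dots,e_r$ be the draws that land in $E$, in order. Given $r$, they are i.i.d. uniform on $E$. By Fact 4.2,

$$r\le2nP(E)+D\qquad\text{and}\qquad nP(E)\le2r+2D.$$

If $r<D$, then $P(E)\le4D/n\le\gamma/64$, and $Q=\emptyset$ works. So assume $r\ge D$. Then $P(E)\le4r/n$.

**The mixture.** Let $\alpha=D/(\Lambda r)$, and give each $F\in\mathcal F$ weight $1$. For $t=1,\dots,r$, do the following.

1. Let $v_t(i)$ be the weighted fraction of sets containing $i$, and let $Q_t=\{i:v_t(i)>\alpha\}$.
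2. If $e_t\notin Q_t$, multiply by $\Lambda$ the weight of every set containing $e_t$.

Let $Q$ consist of the indices that lie in more than half of $Q_1,\dots,Q_r$.

**The region is small.** Every set in $\mathcal F$ has mass at most $4\gamma$, so the average of $v_t$ over the pool is at most $4\gamma$. Markov's inequality gives $P(Q_t)\le4\gamma/\alpha$. Hence

$$P(Q)\le\frac{8\gamma}\alpha=\frac{8\gamma\Lambda r}D=O\big(\Lambda(P(E)+\gamma)\big)=O(\Lambda k\gamma).$$

**The region misses little.** An update happens only when $v_t(e_t)\le\alpha$. So it multiplies the total weight by at most $1+\Lambda\alpha=1+D/r$, and the final total is at most $|\mathcal F|e^D$.

The final weight of $F_{c^\circ}$ is $\Lambda^u$, where $u$ counts the $t$ with $e_t\in F_{c^\circ}\setminus Q_t$. Since $\ln\Lambda=\frac14\ln(2/\gamma)$,

$$u\le\frac{\ln|\mathcal F|+D}{\ln\Lambda}\le C_1D$$

for an absolute constant $C_1$ that does not depend on $C$.

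Given $r$, the set $Q_t$ depends only on $e_1,\dots,e_{t-1}$. Fact 4.2 therefore gives

$$\sum_tP(F_{c^\circ}\setminus Q_t\mid E)\le2(C_1+1)D.$$

An index outside $Q$ lies outside at least half of the $Q_t$. Therefore,

$$P\big((F_{c^\circ}\cap E)\setminus Q\big)\le\frac{4r}n\cdot\frac{4(C_1+1)D}r=\frac{16(C_1+1)D}n.$$

This is at most $\gamma/64$ when $C$ is large enough. ∎

## 9 Impossibility results

We show that the second term of Theorem 3 is necessary. Needle-in-a-haystack constructions of this kind are standard (see [HY15]). We include a proof to obtain the exact dependence on both $d$ and $\delta$.

**Claim 9.1.** *Let $\mathcal C$ consist of the functions on $\mathbb N$ with at most $d$ positive points. It has VC dimension $d$. For $\varepsilon\le1/256$ and $\delta\le1/8$, reaching excess error $\varepsilon$ with probability $1-\delta$ requires $\Omega(d_\delta/\varepsilon)$ queries, even when $\beta\le2\varepsilon$.*

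*Proof.* Suppose $q$ queries suffice. We may assume that the learner never makes more than $q$.

**Dependence on $d$.** Let $B=\lfloor1/(16\varepsilon)\rfloor\ge16$. Take the uniform distribution on $d$ blocks of $B$ points. In each block, independently, one uniformly random point is positive. Suppose $q\le dB/16$.

For each block in which the output has exactly one positive point, add a query to that point. There are now at most $dB/8$ queries. A block can be classified perfectly only if its positive point was queried.

At most $d/2$ blocks receive more than $B/4$ queries. In any block, the first $\lfloor B/4\rfloor$ queries find the positive point with probability at most $1/4$. Indeed, once the other blocks and the learner's randomness are fixed, the queries up to the first hit are fixed too.

So at most $3d/4$ positive points are found in expectation. By Markov's inequality, with probability at least $1/7$, more than $d/8$ blocks contain a mistake. The error then exceeds $1/(8B)\ge2\varepsilon$, although $\beta=0$. This contradicts $\delta\le1/8$, so $q=\Omega(d/\varepsilon)$.

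**Dependence on $\delta$.** Let $B=\lfloor1/(4\varepsilon)\rfloor$, with $x$ uniform on $[B]$. Under $\mathcal D_0$, all labels are negative. Under $\mathcal D_j$, the only change is that examples at $j$ are positive with probability $3/4$. Under $\mathcal D_j$ we have $\beta=1/(4B)\le2\varepsilon$, and predicting $-1$ at $j$ costs excess error at least $1/(2B)>\varepsilon$.

Under $\mathcal D_0$, a successful output is negative on all of $[B]$. Some $j$ receives at most $q/B$ queries in expectation. So with probability at least $1/2$, the learner queries examples at $j$ at most $4q/B$ times and predicts $-1$ there.

Under $\mathcal D_j$, the same transcripts have total probability at least $\frac12\cdot4^{-4q/B}$, and the learner fails on them. This probability must be at most $\delta$. Hence $q=\Omega(\ln(1/\delta)/\varepsilon)$. ∎

## References

- [ACSZ23] I. Aden-Ali, Y. Cherapanamjeri, A. Shetty, N. Zhivotovskiy. Optimal PAC bounds without uniform convergence. FOCS 2023.
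- [AHV25] J. Asilis, M. M. Høgsgaard, G. Velegkas. On agnostic PAC learning in the small error regime. NeurIPS 2025.
- [BDL09] A. Beygelzimer, S. Dasgupta, J. Langford. Importance weighted active learning. ICML 2009.
- [BHLZ10] A. Beygelzimer, D. Hsu, J. Langford, T. Zhang. Agnostic active learning without constraints. NeurIPS 2010.
- [Bla26] G. Blanc. Robust learning with optimal error. arXiv:2604.02555, 2026.
- [Bre96] L. Breiman. Bagging predictors. Machine Learning, 1996.
- [DGL96] L. Devroye, L. Györfi, G. Lugosi. *A Probabilistic Theory of Pattern Recognition*. Springer, 1996.
- [DHM07] S. Dasgupta, D. Hsu, C. Monteleoni. A general agnostic active learning algorithm. NeurIPS 2007.
- [HAHLS15] T.-K. Huang, A. Agarwal, D. Hsu, J. Langford, R. Schapire. Efficient and parsimonious agnostic active learning. NeurIPS 2015.
- [Han25] S. Hanneke. Agnostic active learning is always better than passive learning. NeurIPS 2025.
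- [Hau95] D. Haussler. Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik–Chervonenkis dimension. JCTA, 1995.
- [HLZ24] S. Hanneke, K. G. Larsen, N. Zhivotovskiy. Revisiting agnostic PAC learning. FOCS 2024.
- [HY15] S. Hanneke, L. Yang. Minimax analysis of active learning. JMLR, 2015.
- [Kää06] M. Kääriäinen. Active learning in the non-realizable case. ALT 2006.
- [Lar23] K. G. Larsen. Bagging is an optimal PAC learner. COLT 2023.
- [Lit88] N. Littlestone. Learning quickly when irrelevant attributes abound. Machine Learning, 1988.
- [Mon26] O. Montasser. Bagging robustly learns VC classes with linear sample complexity. Preprint, 2026.
- [MQZ26] M. E. Mathiasen, J. Qian, N. Zhivotovskiy. An optimal agnostic PAC algorithm. Preprint, 2026.
- [Ver18] R. Vershynin. *High-Dimensional Probability*. Cambridge University Press, 2018.
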